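\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Coll}{Coll}
\DeclareMathOperator{\Mat}{Mat}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{A Hasse principle for twisted patterns in large subsets of $\bZ^N$}
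\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Multiple recurrence, measure rigidity, adeles, invariants}
\subjclass[2020]{Primary: 37A44; Secondary: 05D10, 11B30, 20G30}

\begin{abstract}
Let $G<\GL_N$ be a connected algebraic group over $\bQ$. We determine exactly when the following holds: for all $\delta>0$ and $m\geq 1$ there is an integer $k\geq1$ such that
\[
\Psi(kF)\subset\Psi(E-b)\quad\text{for some $b\in E$},
\]
whenever $\Psi$ is $G$-invariant, $E\subset\bZ^N$ has upper Banach density at least $\delta$, and $F\subset\bZ^N$ has $m$ elements. The only obstructions are local: $G(\bQ_v)$ must be unbounded on each composition factor of $\bQ_v^N$, at every place $v$. For instance, the norm form of a number field $\bQ[T]/(f)$ has this property if and only if $f$ is reducible over $\bR$ and over every $\bQ_p$. The main step is a classification of the $G(\bQ)$-invariant probability measures on $(\bA/\bQ)^N$, for \emph{every} connected $G$ and with no entropy hypothesis, together with a fixed point theorem. For algebraic tori this is an adelic analogue of Furstenberg's $\times2,\times3$ conjecture. It also shows that every subset of $\bQ^2$ of positive density contains two points at distance $n!$ for all large $n$, which answers a question of Kahle.
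\end{abstract}

\maketitle

\section{Introduction}

Our starting point is the following theorem. The upper Banach density $d^*$ is recalled in Appendix I.

\begin{theorem}[Bj\"orklund and Bulinski \cite{BB}]\label{BB}
Suppose that $\Gamma<\GL_N(\bZ)$ is non-trivial, finitely generated and strongly irreducible, and that its Zariski closure is connected, semisimple and without compact factors. Fix a $\Gamma$-invariant function $\Psi$ on $\bZ^N$, a set $E\subset\bZ^N$ with $d^*(E)>0$, and $m\geq1$. Then there is $k\geq 1$ such that each $m$-element set $F\subset\bZ^N$ satisfies
\begin{equation}\label{pattern}
\Psi(kF)\subset\Psi(E-b)\quad\text{for some $b\in E$}.
\end{equation}
\end{theorem}

Here $k$ does not see the shape of $F$, but it does depend on $E$. In the applications $\Psi$ is a polynomial map, so it is invariant under all rational points of an algebraic group. One would like to know which groups give rise to such a theorem, and when $k$ depends on $E$ only through its density.

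\begin{definition}
A function $\Psi$ on $\bZ^N$ has \emph{uniform patterns} if for all $\delta>0$ and $m\geq1$ there is $k\geq1$ such that \eqref{pattern} holds for all $E$ with $d^*(E)\geq\delta$ and all $F$ with $|F|=m$.
\end{definition}

Uniformity of this kind has been studied case by case, mostly in the weaker form $\Psi(k\bZ^N)\subset\Psi(E-E)$. Fish \cite{Fish} treated $\Psi(x,y)=xy$ for product sets, and Goswami and Liu \cite{GL} recently treated it for all $E\subset\bZ^2$. Bulinski and Fish \cite{BF} used polynomial orbits of unipotent elements to handle certain quadratic forms and other homogeneous polynomials; see also Cullman and Skinner \cite{CS}. In this paper we settle the question for all connected algebraic groups. We first describe three consequences. Throughout, $v$ denotes a place of $\bQ$, that is, a prime or $\infty$, and $\bQ_\infty=\bR$.

\subsection{Norm forms}
Let $K$ be a semisimple $\bQ$-algebra, identified with $\bQ^N$ by a choice of basis. Its \emph{norm form} sends $x$ to the determinant of left multiplication by $x$.

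\begin{theorem}\label{norm}
The norm form of $K$ has uniform patterns if and only if there is no place $v$ at which $K\otimes\bQ_v$ is a division algebra.
\end{theorem}

The algebra $\bQ^N$, with $N\geq2$, gives the form $x_1\cdots x_N$. The condition also holds for $\bQ(\sqrt{13},\sqrt{17})$, for every Galois number field with non-solvable Galois group, and for a central division algebra of degree $6$ whose local indices are at most $3$. In these last three examples the group of elements of norm one contains neither a non-trivial rational unipotent element nor a non-trivial $\bQ$-split torus.

\subsection{Quadratic forms}

\begin{theorem}\label{quad}
Let $Q$ be a non-degenerate rational quadratic form in $N\geq2$ variables.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $Q$ has uniform patterns if and only if it has a non-trivial rational zero.
\item Whether or not this is the case, for every $E\subset\bQ^N$ with $d^*(E)>0$ there is $k\geq1$ such that $Q(k\bZ^N)\subset Q(E-E)$.
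\end{enumerate}
\end{theorem}

Theorem \ref{BB} applies to $x^2+y^2-3z^2$. Part (a) shows that for this form the dependence of $k$ on $E$ cannot be removed. Part (b) is a rational counterpart of Magyar's theorem \cite{Mag} on distances in dense subsets of $\bZ^N$, $N\geq5$, and it holds already for $x^2+y^2$.

\begin{corollary}
In every finite colouring of $\bQ^2$, one colour class contains two points at Euclidean distance $n!$ for every sufficiently large $n$.
\end{corollary}

In particular, no finite colouring of the plane avoids all factorial distances. This answers a question of Kahle \cite[Problem 60.14]{Soi}, listed as open in \cite{Kov}.

\subsection{Chromatic numbers of orbits}
From now on $G$ is a connected linear algebraic group over $\bQ$. A \emph{$G$-module} is a finite-dimensional $\bQ$-vector space with an algebraic representation of $G$ defined over $\bQ$.

\begin{definition}
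Let $a$ be a vector in a $G$-module and let $M_a$ be the $\bQ$-span of $G(\bQ)a$. We call $a$ \emph{confined} if, for some place $v$, some non-zero linear functional on $M_a\otimes\bQ_v$ is bounded on $G(\bQ_v)a$.
\end{definition}

Equivalently, the functional has a bounded orbit. The closure of $G(\bQ)$ has finite index in $G(\bQ_v)$, see \cite[\S7.3]{PR}. Hence boundedness of an orbit can always be tested with either group.

\begin{theorem}\label{chrom}
Let $G<\GL_N$ and $a\in\bQ^N\setminus\{0\}$. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $E-E$ meets $G(\bQ)a$ for every $E\subset\bQ^N$ with $d^*(E)>0$.
\item The Cayley graph of $\bQ^N$ defined by $G(\bQ)a$ has infinite chromatic number.
\item The vector $a$ is not confined.
\end{enumerate}
\end{theorem}

For quadratic forms, related results were obtained by Bardestani and Mallahi-Karai \cite{BMK} for measurable colourings over local fields, and by Davies \cite{Dav}.

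\subsection{Invariant patterns for arbitrary algebraic groups}
Let $G<\GL_N$. We call a function $\Psi$ on $\bZ^N$ \emph{$G$-invariant} if it takes the same value at any two integer vectors in the same $G(\bQ)$-orbit. Our main combinatorial result is the following.

\begin{theorem}\label{general}
For a connected algebraic $\bQ$-group $G<\GL_N$, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every $G$-invariant function has uniform patterns.
\item For every $G$-invariant $\Psi$ and $\delta>0$ there is $k_o$ such that each $E\subset\bZ^N$ with $d^*(E)\geq\delta$ satisfies $\Psi(k\bZ^N)\subset\Psi(E-E)$ for some $1\leq k\leq k_o$.
\item At every place $v$, the group $G(\bQ_v)$ has unbounded image on every composition factor of $\bQ_v^N$.
\end{enumerate}
\end{theorem}

The group need not be reductive and the representation need not be completely reducible. Condition (iii) is checked for our examples in Appendix II.

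\begin{remark}
Our proof gives no explicit bound on $k$. It also needs all of $G(\bQ)$, so it does not contain Theorem \ref{BB}. For orbits of $\SL_N(\bZ)$ the uniform statement is false \cite[Example 1.2]{CS}.
\end{remark}

\subsection{Twisted multiple recurrence}
For actions of rational vector spaces no dilation is needed.

\begin{theorem}\label{main}
Let $V$ be a $G$-module whose additive group acts on a probability space $(Y,\nu)$, preserving $\nu$. If none of $a_1,\ldots,a_m\in V$ is confined, then every measurable $B\subset Y$ satisfies
\[
\sup_{g_1,\ldots,g_m\in G(\bQ)}\nu\Big(B\cap\bigcap_{j=1}^m (g_ja_j)\cdot B\Big)\geq\nu(B)^{m+1}.
\]
\end{theorem}

A compactness argument, given in Appendix I, transfers this to the integers.

\begin{corollary}\label{maincor}
Assume condition \textup{(iii)} of Theorem \ref{general}. For all $\eps>0$ and $m\geq1$ there is $k=k(G,m,\eps)$ with the following property. For all $E\subset\bZ^N$ and $a_1,\ldots,a_m\in k\bZ^N$ there are $g_j\in G(\bQ)$ with $g_ja_j\in\bZ^N$ and
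\[
d^*\Big(E\cap\bigcap_{j=1}^m(E-g_ja_j)\Big)\geq d^*(E)^{m+1}-\eps.
\]
\end{corollary}

\subsection{Proofs of Theorems \ref{chrom} and \ref{general} using twisted recurrence}
In Theorem \ref{general}, assume (iii). Apply Corollary \ref{maincor} with $\eps<\delta^{m+1}$ to $kF=\{a_1,\ldots,a_m\}$. Any $b$ in the intersection has $\Psi(a_j)=\Psi(g_ja_j)\in\Psi(E-b)$ for all $j$, which is (i). The case $m=1$ of (i) gives (ii).

In Theorem \ref{chrom}, (iii) implies (i) by Theorem \ref{main} and the correspondence principle. Next, (i) implies (ii) because some colour class has positive density. In both theorems the implication from (ii) to (iii) is elementary, and is proved in Section \ref{obstructions}.

\subsection{Measure rigidity on adelic solenoids}
Let $\bA$ be the adele ring of $\bQ$. For a finite-dimensional $\bQ$-vector space $V$, put
\[
V_v=V\otimes\bQ_v,\qquad V_\bA=V\otimes\bA,\qquad X_V=V_\bA/V.
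\]
The compact group $X_V$ is the Pontryagin dual of the discrete group $V^*$. Its closed connected subgroups are the groups $X_W$, where $W\subset V$ is a subspace, and $X_V/X_W=X_{V/W}$. A measure is invariant under translation by $X_W$ exactly when its Fourier transform vanishes outside $W^\perp\subset V^*$.

\begin{definition}
Let $V$ be a $G$-module. A probability measure on $X_V$ is \emph{elementary} if there is a submodule $W\subset V$ such that the measure is $X_W$-invariant, and its projection to $X_{V/W}$ is the image of a compactly supported $G(\bQ)$-invariant probability measure on $(V/W)_\bA$.

An \emph{affine flow} on $X_V$ is a non-empty, weak*-compact, convex, $G(\bQ)$-invariant set of probability measures on $X_V$.
\end{definition}

Elementary measures are $G(\bQ)$-invariant. Everything above rests on the following theorem.

\begin{theorem}\label{rigid}
Let $G$ be any connected linear algebraic $\bQ$-group and $V$ any $G$-module.
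\begin{enumerate}[label=\textup{(\alph*)}]
\item Every affine flow on $X_V$ contains a $G(\bQ)$-invariant measure.
\item Every ergodic $G(\bQ)$-invariant probability measure on $X_V$ is elementary.
\end{enumerate}
\end{theorem}

If $V$ satisfies condition (iii) of Theorem \ref{general}, then the ergodic measures are just the Haar measures of the invariant subsolenoids $X_W$.

Part (b) is due to Lindenstrauss \cite{Lin} for $\bQ^*$ acting on $\bA/\bQ$; see also \cite{EL}. For groups generated by unipotent elements, Bekka and Francini \cite{BeF} derived a classification from Ratner's theorems. We understand that a statement of similar flavour, for the much larger group of all algebraic rotations of the plane, appears in \cite{OAI}. To our knowledge (b) is new already for general tori, including the group of rational rotations of the plane. We obtain nothing about finitely generated abelian groups, where Furstenberg's conjecture lives.

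The deep input is the positive entropy theorem of Einsiedler and Lindenstrauss \cite{EL}. It reduces the problem to affine flows in which \emph{every} measure is zero-dimensional in all unbounded directions. We then use that $G(\bQ)$ has polynomially many elements of bounded height. The translates of a point by these elements are well separated unless the point is close to a rational one, and separation contradicts zero dimension.

Several ideas are borrowed. Disjoint translates were used to produce entropy by Bourgain and Lindenstrauss \cite{BL}, and the passage from dimension to entropy by averaging appears in \cite{BLMV}. The drift function in Lemma \ref{semisimple} follows Eskin and Margulis \cite{EM} and Benoist and Quint \cite{BQ}. The use of $m$ independent averages below comes from \cite{BB}, and a passage from $\bZ^2$ to $\bQ^2$ is also made in \cite{GL}.

\subsection{Proof of Theorem \ref{main} using Theorem \ref{rigid}}
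Let $\delta=\nu(B)$ and let $s$ be the supremum in the theorem. Consider the translation invariant probability measures $\lambda$ on $\{0,1\}^V$, with coordinates $\omega_u$, for which
\[
\int\omega_0\,d\lambda=\delta\quad\text{and}\quad\int\omega_0\,\omega_{g_1a_1}\cdots\omega_{g_ma_m}\,d\lambda\leq s\quad\text{for all $g_j\in G(\bQ)$}.
\]
They form a compact convex $G(\bQ)$-invariant set, which contains the law of $(1_{u\cdot B})_{u\in V}$. Let $\sigma$ be the spectral measure of $\omega_0$ on $\widehat V=X_{V^*}$. It has mass $\delta$, and it depends on $\lambda$ affinely, continuously and equivariantly. By Theorem \ref{rigid}(a) we may choose $\lambda$ so that $\sigma$ is $G(\bQ)$-invariant.

Let $a$ be one of the $a_j$, and put $M=M_a$. Let $\tau$ be an ergodic invariant probability measure on $\widehat M=X_{M^*}$, and take $W\subset M^*$ from Theorem \ref{rigid}(b). If $W=0$, then $\tau=\delta_0$, because no non-zero vector of any $M^*_v$ has a bounded orbit. If $W\neq0$, then $\widehat\tau$ vanishes outside the proper submodule $W^\perp$ of $M$.

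For a proper submodule $M'\subset M$ and $h\in G(\bQ)$, the set $\{g: ga-ha\in M'\}$ is a proper Zariski closed subset of $G$. Indeed, otherwise a non-zero functional would be constant on the orbit of $a$. There are countably many $M'$, and $G(\bQ)$ is Zariski dense in the irreducible variety $G$. So we can choose $h_1,h_2,\ldots\in G(\bQ)$ such that, for each $M'$ and all large $i$, we have $h_ia-h_la\notin M'$ for all $l<i$. Expanding the square gives
\[
\int\Big|\frac1n\sum_{i=1}^n\chi(h_ia)\Big|^2d\tau(\chi)\longrightarrow0\quad\text{for every ergodic $\tau\neq\delta_0$}.
\]
Now decompose the projection of $\sigma$ to $\widehat M$ into ergodic components. We find that $\frac1n\sum_i\chi(h_ia)$ tends in $L^2(\sigma)$ to the indicator function of $\{\chi:\chi|_M=1\}$. Thus $\frac1n\sum_i\omega_{h_ia}$ tends in $L^2(\lambda)$ to the conditional expectation of $\omega_0$ on the $M$-invariant sets.

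Write $f_j$ for this conditional expectation when $a=a_j$. Multiplying the $m$ averages, we get $s\geq\int\omega_0f_1\cdots f_m\,d\lambda$. Since $\int\omega_0/f_j\,d\lambda\leq1$, with $0/0=0$, H\"older's inequality shows that $\int\omega_0f_1\cdots f_m\,d\lambda\geq\delta^{m+1}$. This last step is Chu's inequality \cite{Chu}. \qed

\section{Proof of Theorem \ref{rigid}}

We fix a basis in every rational vector space and use the maximum norm $\|\cdot\|_v$ at each place. A rational vector or matrix has \emph{height} at most $H$ if it can be written with a common denominator so that all the integers involved have absolute value at most $H$. Two distinct vectors of height at most $H$ satisfy
\begin{equation}\label{liouville}
\|\beta-\beta'\|_p\geq(2H^2)^{-1}\quad\text{for every prime $p$}.
\end{equation}

We use the following standard facts; see \cite[\S\S11, 18]{Bor} and \cite[\S2.1]{PR}. The group $G$ has a Levi decomposition over $\bQ$. Every semisimple element of $G(\bQ)$ lies in a maximal torus defined over $\bQ$. A connected reductive group is generated by the conjugates of a maximal torus. Finally, there is a dominant rational map over $\bQ$ from an affine space to $G$, so $G(\bQ)$ is Zariski dense.

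A \emph{rational curve} is an element $g(s)\in G(\bQ(s))$. Its value at a large integer $s$ acts on a given module by a matrix of height $s^{O(1)}$. Restricting the dominant map to a rational line, we see:
\begin{equation}\label{curve}
\parbox{0.85\textwidth}{If a vector $y$ in a representation over $\bQ$ or $\bQ_v$ is not fixed by $G$, then $g(s)y$ is non-constant for some rational curve $g(s)$.}
\end{equation}

For semisimple $t\in G(\bQ)$, let $V_v^0(t)\subset V_v$ be the $t$-invariant subspace corresponding to the eigenvalues of $v$-adic absolute value one.

\begin{lemma}\label{split}
Let $T$ be a $\bQ$-torus with splitting field $L$, and let $V$ be a $T$-module.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $p$ splits completely in $L$, there is $t\in T(\bQ)$ with $V_p^0(t)=V_p^T$.
\item There are $t',t''\in T(\bQ)$ such that $\lambda(t')$ and $\lambda(t'')$ are multiplicatively independent for every non-trivial weight $\lambda$ of $V$.
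\end{enumerate}
\end{lemma}

\begin{proof}
Choose a cocharacter $\xi$ with $\langle\lambda,\xi\rangle\neq0$ for all non-trivial weights $\lambda$. Let $p'\neq p$ be another completely split prime, and let $w$ be a place of $L$ above $p$. Take $\pi\in L$ with valuation $1$ at $w$ and $0$ at all other places above $pp'$. The product $t$ of the Galois conjugates of $\xi(\pi)$ lies in $T(\bQ)$, and
\[
\lambda(t)=\prod_{\gamma\in\operatorname{Gal}(L/\bQ)}\gamma(\pi)^{\langle\lambda,\gamma\xi\rangle}.
\]
This number has valuation $\langle\lambda,\xi\rangle$ at $w$ and is a unit above $p'$, which proves (a). For (b), take $t'=t$ and construct $t''$ with $p$ and $p'$ interchanged.
\end{proof}

\subsection{Reductions}
For an affine flow $\cC$ and $0<c\leq1$, let $\cC_c$ be the set of probability measures $\tau$ such that $c\tau\leq\sigma$ for some $\sigma\in\cC$. This is again an affine flow. Put $\cC_+=\bigcup_c\cC_c$, and note that $(\cC_c)_+=\cC_+$.

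\begin{proposition}\label{key}
For every affine flow $\cC$, the set $\cC_+$ contains an elementary measure.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{rigid} from Proposition \ref{key}]
By compactness, there is an invariant measure $\eta\geq0$ of maximal mass subject to $\eta\leq\sigma$ for some $\sigma\in\cC$. Suppose that its mass is less than one. Then the measures $\sigma-\eta$, with $\eta\leq\sigma\in\cC$, form an affine flow after normalization. The proposition lets us enlarge $\eta$, a contradiction. This proves (a).

For (b), take $\cC=\{\sigma\}$. An invariant probability measure dominated by a multiple of the ergodic measure $\sigma$ equals $\sigma$.
\end{proof}

We prove the proposition by induction on $\dim V$. Call $\cC$ \emph{reduced} if no measure in $\cC_+$ is $X_W$-invariant for a non-zero \emph{subspace} $W\subset V$. In that case every $\cC_c$ is reduced too.

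Suppose first that $\cC$ is not reduced, so that some $\tau\in\cC_c$ is $X_{W_o}$-invariant with $W_o\neq0$. Let $W$ be the submodule generated by $W_o$. For $b\in V^*\setminus W^\perp$, the condition $b\in(gW_o)^\perp$ defines a proper Zariski closed subset of $G$. Choose $g_n\in G(\bQ)$ which eventually avoid each of these countably many sets. Any limit point of $g_n\tau$ is then $X_W$-invariant. The $X_W$-invariant members of $\cC_c$ therefore form an affine flow, which we identify with a flow on $X_{V/W}$. The induction hypothesis finishes the proof in this case.

\emph{From now on $\cC$ is reduced.} We shall find a compactly supported invariant probability measure on $V_\bA$ whose image lies in $\cC_+$. Let $U$ be the unipotent radical of $G$.

\begin{lemma}\label{unipotent}
Some measure in $\cC$ is supported on $X_{V^U}$.
\end{lemma}

\begin{proof}
As $U(\bQ)$ is amenable, it fixes some $\sigma\in\cC$. Let $\xi$ be a rational element of the Lie algebra of $U$. For $x\in X_V$, $b\in V^*$ and $s\in\bQ$,
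\[
\langle\exp(s\xi)x,b\rangle=\langle x,b\rangle\prod_{j\geq1}\psi_j(s^j),\qquad\text{where }\psi_j(r)=\langle\xi^jx/j!,rb\rangle.
\]
Each $\psi_j$ is a character of $\bQ$. Along a F\o lner sequence in $\bQ$, the averages of the product tend to zero unless all $\psi_j$ are trivial. This is Weyl's theorem, which follows from van der Corput's inequality by induction on the degree.

For fixed $x$, the vectors $b$ for which all $\psi_j$ are trivial form a subspace $W(x)^\perp$. Averaging over $s$ and comparing Fourier transforms gives
\[
\sigma=\int\delta_x*m_{W(x)}\,d\sigma(x),
\]
where $m_W$ is the Haar probability measure on $X_W$. There are countably many subspaces and $\cC$ is reduced. Hence $W(x)=0$, and so $\xi x=0$, almost surely. Now let $\xi$ run through a basis.
\end{proof}

Replace $V$ by $V^U$, $G$ by a Levi subgroup, and $\cC$ by the set of its members supported on $X_{V^U}$. \emph{We may thus assume that $G$ is reductive.} We fix a maximal $\bQ$-torus $T_o$, a prime $p$ which splits completely in its splitting field, and $t_o\in T_o(\bQ)$ with $V_p^0(t_o)=V_p^{T_o}$. Since the conjugates of $T_o$ generate $G$,
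\begin{equation}\label{fixed}
\text{every $G$-invariant subspace of $V_p^0(t_o)$ lies in $V_p^G$.}
\end{equation}

\subsection{Entropy and collisions}
We quote \cite[Theorem 1.1]{EL}. A solenoid is a compact connected abelian group whose dual embeds in a finite-dimensional $\bQ$-vector space.

\begin{theorem}[Einsiedler and Lindenstrauss]\label{EL}
Let $\bZ^d$, $d\geq2$, act by automorphisms on a solenoid $X$, with no non-trivial quotient group on which the action is virtually cyclic. Let $\mu$ be an ergodic invariant probability measure. Then there are a finite index subgroup $\Lambda<\bZ^d$, a decomposition $\mu=\frac1J(\mu_1+\cdots+\mu_J)$ into $\Lambda$-invariant probability measures, and closed $\Lambda$-invariant subgroups $Y_j<X$ with the following property: $\mu_j$ is invariant under translation by $Y_j$, and its image in $X/Y_j$ has zero entropy for every element of $\Lambda$.
\end{theorem}

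Let $t\in G(\bQ)$ be semisimple. Let $\Omega\subset V_\bA$ be a compact neighbourhood of $0$, so small that $t^i\Omega-\Omega$ meets $V$ only in $0$ for $|i|\leq1$. Let $\cP$ be a finite Borel partition of $X_V$ which is \emph{$\Omega$-fine}, meaning that the difference of any two points of an atom has a lift in $\Omega$. Put $\cP_t^n=\bigvee_{|i|\leq n}t^i\cP$.

If $x,x'$ lie in one atom of $\cP_t^n$, then the unique lift $y\in\Omega$ of $x-x'$ satisfies $t^iy\in\Omega$ for $|i|\leq n$, by induction on $|i|$. Consequently, for each place $v$ there is $\kappa=\kappa(t,v)>0$ with
\begin{equation}\label{bowen}
\dist\big(y_v,V_v^0(t)\big)\ll e^{-\kappa n}.
\end{equation}

In particular, the points whose entire $t$-orbit stays in $\Omega+V$ lift to a compact subset of $\prod_vV_v^0(t)$, on which $t$ acts equicontinuously. So $t$ is entropy-expansive in the sense of Bowen \cite{Bow}. Therefore $\sigma\mapsto h_\sigma(t)$ is upper semicontinuous on $t$-invariant measures \cite{Mis}.

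\begin{lemma}\label{zero}
If $t\in G(\bQ)$ is semisimple and $\sigma\in\cC$ is $t$-invariant, then $h_\sigma(t)=0$.
\end{lemma}

\begin{proof}
Suppose not. Take a $\bQ$-torus $T$ containing $t$, and $t',t''$ as in Lemma \ref{split}(b). Let $\bZ^3$ act through $t,t',t''$. Finite averages of $\sigma$ under this action have the same $t$-entropy as $\sigma$. By upper semicontinuity we may therefore assume that $\sigma$ is $\bZ^3$-invariant.

Write $V=V^T\oplus V'$ as a $T$-module. Each ergodic component of $\sigma$ has the form $\delta_x\times\mu$, with $\mu$ ergodic on $X_{V'}$. By the choice of $t'$ and $t''$, Theorem \ref{EL} applies to $\mu$. If $h_\mu(t)>0$, then a power of $t$ has positive topological entropy on one of the groups $Y_j$.

This $Y_j$ is not totally disconnected. Otherwise its dual would be a torsion quotient of $(V')^*$, hence the union of its $n$-torsion subgroups, which are finite and invariant. Then $Y_j$ would be an inverse limit of finite systems, and would have zero entropy. So $Y_j$ contains some $X_W$ with $W\neq0$.

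There are countably many pairs $(W,J)$. For one of them, a positive proportion of the ergodic components of $\sigma$ dominate an $X_W$-invariant measure of mass $1/J$. This condition is closed and convex, so it also holds for their barycentre. That is impossible, because $\cC$ is reduced.
\end{proof}

Let $V_v^b$ be the intersection of the spaces $V_v^0(t)$ over all semisimple $t\in G(\bQ)$. It is a $G$-invariant subspace which contains $V_v^G$. By \eqref{fixed}, $V_p^b=V_p^G$.

\begin{lemma}\label{bounded}
There are constants $C_v$, equal to $1$ for all but finitely many $v$, such that $\|gy\|_v\leq C_v\|y\|_v$ for all $g\in G(\bQ)$ and $y\in V_v^b$.
\end{lemma}

\begin{proof}
This is Burnside's argument. The span $\cA$ of $G(\bQ)$ in $\operatorname{End}(V)$ is a semisimple algebra, so the trace form is non-degenerate on it. Choose a basis $g_i$ of $\cA$ from $G(\bQ)$, and let $g_i^*\in\cA$ be the dual basis. The space $V_v^b$ is invariant under $\cA_v$ and under its commutant, so it is the image of a central idempotent $e_v\in\cA_v$. For $g\in G(\bQ)$ we get
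\[
ge_v=\sum_i\tr\big(gg_i|V_v^b\big)\,g_i^*.
\]
By the Jordan decomposition, all eigenvalues of $gg_i$ on $V_v^b$ have absolute value one. So the traces are bounded by $1$ at finite places and by $\dim V$ at $\infty$. The rational matrices $g_i^*$ are integral at almost all places.
\end{proof}

Given a finite set $S$ of places and a compact neighbourhood $\Omega$ of $0$ in $V_\bA$, put
\begin{align*}
\Omega_S(\rho)&=\{y\in\Omega:\dist(y_v,V_v^b)\leq\rho\text{ for all }v\in S\},\\
\Coll_\sigma(\rho)&=(\sigma\times\sigma)\{(x,x'):x-x'\in\Omega_S(\rho)+V\}.
\end{align*}
In the next lemma $\sigma$ is not assumed to be invariant under anything.

\begin{lemma}\label{collision}
Fix $S$, $\Omega$ and $\eps>0$. For all sufficiently small $\rho$, we have $\Coll_\sigma(\rho)\geq\rho^\eps$ for every $\sigma\in\cC$. The same holds for each flow $\cC_c$.
\end{lemma}

\begin{proof}
Suppose that the inequality fails for $\sigma_j\in\cC$ and $\rho_j\to0$. Choose semisimple $t_1,\ldots,t_r\in G(\bQ)$ with $\bigcap_lV_v^0(t_l)=V_v^b$ for all $v\in S$. Shrink $\Omega$ so that \eqref{bowen} applies to each $t_l$. Put $n_j=\lceil C\log(1/\rho_j)\rceil$ with $C$ large. Then, for any $\Omega$-fine $\cP$ and large $j$, two points in one atom of
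\[
\cP_j=\bigvee_{l=1}^r\cP_{t_l}^{n_j}
\]
differ by an element of $\Omega_S(\rho_j)+V$.

Pass to a subsequence along which $\frac1{2n_j+1}\sum_{|i|\leq n_j}t_l^i\sigma_j$ converges for each $l$. The limit $\tau_l$ is $t_l$-invariant and lies in $\cC$. Choose $\cP$ so that the boundaries of its atoms are null for every $\tau_l$. Misiurewicz's estimate from the proof of the variational principle \cite[Theorem 8.6]{Wal}, followed by Lemma \ref{zero}, gives
\[
\limsup_j\frac{H_{\sigma_j}(\cP_{t_l}^{n_j})}{2n_j+1}\leq h_{\tau_l}(t_l)=0.
\]
Hence $H_{\sigma_j}(\cP_j)=o(n_j)$. By Jensen's inequality,
\[
\Coll_{\sigma_j}(\rho_j)\geq\sum_{D\in\cP_j}\sigma_j(D)^2\geq e^{-H_{\sigma_j}(\cP_j)}=\rho_j^{o(1)},
\]
a contradiction. The last assertion holds because $\cC_c$ is also reduced.
\end{proof}

\subsection{Rationality at one place}
Let $Z\subset T_o$ be the connected centre of $G$. Decompose $V$ into submodules
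\[
V=V^G\oplus V_1\oplus V_2,\qquad\text{where }V^Z=V^G\oplus V_2.
\]
Say that a point of a solenoid $X_{V'}$ is \emph{rational at $p$} if it has a lift $y\in V'_\bA$ with $y_p=0$. Equivalently, the $p$-component of every lift lies in $V'$.

\begin{lemma}\label{centre}
If $\sigma\in\cC$ is $Z(\bQ)$-invariant, then the $X_{V_1}$-component of $\sigma$-almost every point is rational at $p$.
\end{lemma}

\begin{proof}
It suffices to treat the projection $\tau$ of $\sigma$ to $X_{V'}$, where $V'$ is an irreducible summand of the $Z$-module $V_1$. By Schur's lemma, $Z(\bQ)$ spans a field in $\operatorname{End}(V')$. By \eqref{curve}, for every large integer $P$ its image contains $P$ distinct matrices of height $P^{O(1)}$.

Lemma \ref{split} gives $t\in Z(\bQ)$ with no eigenvalue of $p$-adic absolute value one on $V'$. By Lemma \ref{zero}, $h_\tau(t)=0$. Take $\Omega\subset V'_\bA$ and $\cP$ as in \eqref{bowen}. By the Shannon--McMillan--Breiman theorem, for almost every $x$ the atom of $\cP_t^n$ containing $x$ has measure $e^{-o(n)}$. Fix such an $x$ and a lift $\tilde x$. For any fixed $A$, \eqref{bowen} shows that the set
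\[
D_P=\{\tilde x+y+V':y\in\Omega,\ \|y_p\|_p\leq P^{-A}\}
\]
has $\tau(D_P)>1/P$ for \emph{all} large $P$.

Since $\tau$ is invariant, two of our $P$ matrices, $g\neq g'$, satisfy $gD_P\cap g'D_P\neq\emptyset$. Thus
\[
(g-g')\tilde x+gy-g'y'=b\in V'
\]
with $y,y'$ as in the definition of $D_P$. The points $\tilde x,y,y'$ lie in a fixed compact set, so $b$ has height $P^{O(1)}$. The matrix $g-g'$ is invertible. Put $\beta_P=(g-g')^{-1}b\in V'$. There is a constant $C$, independent of $A$, such that for large $P$ the vector $\beta_P$ has height at most $P^C$ and
\[
\|\tilde x_p-\beta_P\|_p\leq P^{C-A}.
\]
Take $A>3C$. By \eqref{liouville}, $\beta_P=\beta_{P+1}$ for all large $P$. Hence $\tilde x_p$ equals this rational vector.
\end{proof}

\begin{lemma}\label{semisimple}
There is a $Z(\bQ)$-invariant $\sigma\in\cC$ for which the $X_{V_2}$-component is rational at $p$ with positive probability.
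\end{lemma}

\begin{proof}
The $Z(\bQ)$-invariant members of $\cC$ form an affine flow, since $Z$ is central. So we may assume $V_2\neq0$. The image $\bar G$ of $G$ in $\GL(V_2)$ is connected and semisimple. Choose a finitely generated group $\Gamma<G(\bQ)$ which contains $t_o$ and has Zariski dense image in $\bar G$; see \cite[Theorem 3]{Tits}. Let $S\supset\{\infty,p\}$ be a finite set of places outside which $\Gamma$ acts on $V_2$ by integral matrices.

For $v\in S$, write $(V_2)_v=E_v^c\oplus E_v^u$, where $E_v^c$ consists of the vectors with bounded $\Gamma$-orbit and $E_v^u$ is a $G$-invariant complement. By \eqref{fixed}, $E_p^c=0$. Put
\[
E^u=\bigoplus_{v\in S}E_v^u,\qquad E^c=\prod_{v\in S}E_v^c\times\prod_{v\notin S}\bZ_v^{\dim V_2}.
\]
Then $E^c\oplus E^u$ is an open subgroup of $(V_2)_\bA$. We call the cosets of the image of $E^c$ in $X_{V_2}$ \emph{leaves}.

\emph{Step 1: a drift function.} Let $\mu$ be the uniform measure on a finite symmetric generating set of $\Gamma$ containing the identity. On each irreducible summand of each $E_v^u$, the group $\Gamma$ is unbounded, is strongly irreducible and has determinant one. By Furstenberg's theorem over local fields \cite[Theorem 4.28, Corollary 4.32]{BQbook}, on each summand the integrals $\frac1n\int\log(\|gy\|/\|y\|)\,d\mu^{*n}(g)$ converge to a positive number, uniformly in $y\neq0$.

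Give $E^u$ the maximum of the norms of the summands, and replace $\mu$ by a large convolution power. Taylor expansion in $\alpha$ at $0$ gives $\alpha>0$ and $\theta<1$ with
\[
\int\|gy\|^{-\alpha}\,d\mu(g)\leq\theta\|y\|^{-\alpha}\quad\text{for all $y\in E^u\setminus\{0\}$}.
\]

Choose a compact $\Gamma$-invariant neighbourhood $\Omega^c$ of $0$ in $E^c$, and $r>0$, such that $D=\Omega^c\times\{\|y^u\|\leq r\}$ injects into $X_{V_2}$. Define $f(z)=\|y^u\|^{-\alpha}$ if $z\in X_{V_2}$ has a lift $y\in D$, and $f(z)=0$ otherwise. Then $f$ is finite outside the leaf of $0$.

Let $R\geq1$ bound the operator norms on $E^u$ of the elements in the support of $\mu$. If $z$ has a lift $y\in D$ with $\|y^u\|\leq r/R$, then $gy\in D$ for all $g$ in that support. If it has no such lift, then $f(gz)\leq(r/R^2)^{-\alpha}$ for all these $g$. So $\int f(gz)\,d\mu(g)\leq\theta f(z)+O(1)$ for all $z$. By iteration,
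\begin{equation}\label{drift}
\limsup_n\int f(gz)\,d\mu^{*n}(g)\leq C\quad\text{whenever $f(z)<\infty$},
\end{equation}
with $C$ independent of $z$.

\emph{Step 2: a leaf of positive mass.} Choose $\sigma\in\cC$ which is $Z(\bQ)$-invariant and satisfies $\mu*\sigma=\sigma$. Let $\tau$ be its projection to $X_{V_2}$, and suppose that every leaf is $\tau$-null. Then $f(x-x')<\infty$ for $\tau\times\tau$-almost every pair.

Take $\Omega$ whose projection to $(V_2)_\bA$ lies in $D$. By Lemma \ref{bounded}, $V_v^b$ projects into $E_v^c$. Hence $f\gg\rho^{-\alpha}$ on the projection of $\Omega_S(\rho)$. Now \eqref{drift}, Markov's inequality and Fatou's lemma give, for every $\rho>0$,
\[
\limsup_n\int\Coll_{g\sigma}(\rho)\,d\mu^{*n}(g)\ll\rho^\alpha.
\]
All the measures $g\sigma$ lie in $\cC$, so this contradicts Lemma \ref{collision}.

\emph{Step 3: the leaf is rational.} The leaves of maximal $\tau$-mass thus form a non-empty finite set. It is $\Gamma$-invariant, because $\mu*\tau=\tau$. Let $y$ be a lift of a point on one of these leaves. Then $(g-1)y\in E^c+V_2$ for all $g$ in a finite index subgroup $\Gamma'<\Gamma$. As $E_p^c=0$, we get $(g-1)y_p\in V_2$ for all $g\in\Gamma'$.

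The group $\Gamma'$ has Zariski dense image in $\bar G$, so it fixes no non-zero vector of $V_2$. Thus $y_p$ is the unique solution of a system of linear equations over $\bQ$, and $y_p\in V_2$.
\end{proof}

\subsection{From one place to all places}
By Lemmas \ref{centre} and \ref{semisimple}, some member of $\cC$ gives positive mass to the image of $\{y\in V_\bA:y_p\in V_p^G\}$. This set is $\sigma$-compact. So it carries a compactly supported probability measure $\eta$ whose image in $X_V$ lies in $\cC_+$.

\begin{lemma}\label{allplaces}
For every place $v$, we have $y_v\in V_v^b$ for $\eta$-almost every $y$.
\end{lemma}

\begin{proof}
Suppose that this fails at $v$; necessarily $v\neq p$. Let $\bar y$ denote the image of $y_v$ in $\bar V=V_v/V_v^b$. The space $\bar V$ has no non-zero fixed vector, since $G$ is reductive and $V_v^G\subset V_v^b$. There are countably many rational curves. By \eqref{curve}, after restricting $\eta$ to a compact set and normalizing, there is a single curve $g(s)$ such that $g(s)\bar y$ is non-constant for every $y$ in the support of $\eta$. The image $\tau$ of $\eta$ lies in some $\cC_c$.

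Write the action of $g(s)$ on $V$ as $M(s)/q(s)$, with integer polynomials of degree at most $d$. By compactness, the $\bar V$-valued polynomials $M(s)\bar y$ stay at distance at least some $c_o>0$ from the linear space $\{q(s)z:z\in\bar V\}$. Here distance is measured on coefficients.

Put $S=\{p,v\}$, fix $\Omega$, and for large $P$ consider
\[
\tau_P=\frac1P\sum_{s=P+1}^{2P}g(s)\tau\in\cC_c.
\]
We claim that $\Coll_{\tau_P}(P^{-A})\leq d/P$ if $A$ is a large constant and $P$ is large. This contradicts Lemma \ref{collision} with $\eps<1/A$.

Fix $y,y'$ in the support of $\eta$, and fix $s'\in(P,2P]$. Suppose that $s\in(P,2P]$ satisfies
\[
g(s)y-g(s')y'=\omega+b,\qquad\omega\in\Omega_S(P^{-A}),\quad b\in V.
\]
The image of $b$ in $V/V^G$ has height $P^{O(1)}$. Its $p$-adic norm is $O(P^{-A})$, because $y_p$ and $y'_p$ lie in $V_p^G=V_p^b$. By \eqref{liouville} this image is zero, so $b\in V^G\subset V_v^b$. With $z=g(s')\bar y'$, the $v$-component of the equation now gives
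\[
\|M(s)\bar y-q(s)z\|_v\leq P^{O(1)-A}.
\]
If this held for $d+1$ integers $s\in(P,2P]$, Lagrange interpolation would bound all coefficients of $M(s)\bar y-q(s)z$ by $P^{O(1)-A}<c_o$. So at most $d$ values of $s$ occur, which proves the claim.
\end{proof}

By Lemma \ref{bounded}, the closure $\mathcal K$ of the image of $G(\bQ)$ in $\prod_v\GL(V_v^b)$ is a compact group, and it acts continuously on $V_\bA\cap\prod_vV_v^b$. This closed subgroup of $V_\bA$ carries $\eta$, by Lemma \ref{allplaces}. The average of $\eta$ over $\mathcal K$ is compactly supported and $G(\bQ)$-invariant. Its image in $X_V$ lies in the closed convex hull of the $G(\bQ)$-orbit of the image of $\eta$, and hence in $\cC_+$. This proves Proposition \ref{key} and Theorem \ref{rigid}. \qed

\section{Local obstructions and quadratic forms}\label{obstructions}

\begin{lemma}\label{colour}
Let $D\subset\bQ^N$. Suppose that a $\bQ$-linear map $\phi:\bQ^N\to\bQ_v^r$ sends $D$ into a compact set which does not contain $0$. Then $\bQ^N$ has a finite colouring in which no two points of the same colour differ by an element of $D$. Moreover, there is $\delta>0$ such that for every $n\geq1$ some $E\subset\bZ^N$ satisfies
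\[
d^*(E)\geq\delta\quad\text{and}\quad(E-E)\cap nD=\emptyset.
\]
\end{lemma}

\begin{proof}
Let $e$ be a large integer. If $v=\infty$, colour $x$ by the residues of the integers $\lfloor e\phi_i(x)\rfloor$ modulo $e^2$. If $v$ is a prime, colour $x$ by the digits of the numbers $\phi_i(x)$ in positions $-e,\ldots,e$. When $x$ and $x'$ have the same colour, $\phi(x-x')$ is either very small or very large, so $x-x'\notin D$. For the second assertion, give $x\in\bZ^N$ the colour of $x/n$ and take a colour class of largest density.
\end{proof}

\subsection{The converse implications in Theorems \ref{chrom} and \ref{general}}
Suppose that $a$ is confined at $v$. Divide $M_a\otimes\bQ_v$ by the common kernel of the functionals with bounded orbit. The quotient is non-zero, $G(\bQ_v)$ acts on it through a relatively compact group, and the image of $a$ is non-zero. Extend the quotient map linearly to $\bQ_v^N$. Then Lemma \ref{colour} applies to $D=G(\bQ)a$, which completes the proof of Theorem \ref{chrom}.

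Now suppose that condition (iii) of Theorem \ref{general} fails at $v$. The bounded factor occurs in $(V''/V')_v$ for some composition factor $V''/V'$ of $\bQ^N$. Since $(V''/V')_v$ is completely reducible, the factor is a quotient of it. Choose an integer vector $a\in V''\setminus V'$. Then $M_a$ maps onto $V''/V'$, so $a$ is confined.

Let $\Psi(x)=G(\bQ)x$. Given $k_o$, Lemma \ref{colour} with $n=k_o!$ gives a set $E$ with $d^*(E)\geq\delta$ and $\Psi(na)\notin\Psi(E-E)$. As $na\in k\bZ^N$ for every $k\leq k_o$, condition (ii) fails. \qed

\subsection{Proof of Theorem \ref{quad}(b)}
Let $G=\SO(Q)$ and $\delta=d^*(E)$. If the assertion fails, there are $a_j\in j!\,\bZ^N$ with $Q(a_j)\notin Q(E-E)$. In particular $Q(a_j)\neq0$. The correspondence principle gives a spectral measure $\sigma$ of mass $\delta$ on the dual group of $\bQ^N$ such that
\[
\sigma(\{0\})\geq\delta^2\quad\text{and}\quad\widehat\sigma(ga_j)=0\quad\text{for all $j$ and all $g\in G(\bQ)$}.
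\]
These conditions are closed, convex and invariant. By Theorem \ref{rigid}(a) we may assume that $\sigma$ is invariant.

Let $\tau$ be an ergodic component of $\sigma$, with $W$ as in Theorem \ref{rigid}(b). The form $Q$ vanishes on every proper submodule of $\bQ^N$. So if $W\neq0$, then $\widehat\tau(a_j)=0$ for all $j$.

If $W=0$, then $\tau$ comes from a compactly supported invariant measure $\eta$ on the adelic dual space. For large $j$ the finite places do not contribute to $\widehat\tau(a_j)$, because $j!$ divides $a_j$. Thus $\widehat\tau(a_j)=\widehat{\eta_\infty}(a_j)$, where $\eta_\infty$ is the real marginal of $\eta$. If $Q$ is indefinite, then $\eta_\infty=\delta_0$. If $Q$ is definite, then $\eta_\infty$ is rotation invariant, and $\widehat{\eta_\infty}(a_j)\to\eta_\infty(\{0\})$ since $N\geq2$ and $a_j\to\infty$.

In all cases $\widehat\tau(a_j)$ has a non-negative limit, and the limit is $1$ for $\tau=\delta_0$. By dominated convergence, $\lim_j\widehat\sigma(a_j)\geq\delta^2$, a contradiction. \qed

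\section{Appendix I: Correspondence and compactness}

Let $\Lambda$ be $\bZ^N$ or $\bQ^N$. The upper Banach density $d^*(E)$ of $E\subset\Lambda$ is the supremum of $\limsup_n|E\cap\Phi_n|/|\Phi_n|$ over all F\o lner sequences $(\Phi_n)$ in $\Lambda$. Furstenberg's correspondence principle \cite{Fur} provides a measure preserving action of $\Lambda$ on a probability space $(Y,\nu)$ and a set $B$ such that
\[
\nu(B)=d^*(E)\quad\text{and}\quad d^*\Big(\bigcap_{u\in F}(E-u)\Big)\geq\nu\Big(\bigcap_{u\in F}u\cdot B\Big)\quad\text{for all finite $F\subset\Lambda$}.
\]

\subsection{Proof of Corollary \ref{maincor}}
Let $\cA\subset\Mat_N(\bQ)$ be the span of $G(\bQ)$, with $G$ acting by left multiplication. It is a submodule of a sum of $N$ copies of $\bQ^N$. So every composition factor of $\cA_v$ is one of $\bQ_v^N$, and by (iii) the identity matrix is not confined. Put $V=\cA^m$, and let $e_j\in V$ have the identity matrix in position $j$ and zeros elsewhere.

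Suppose that the corollary fails for every $k=n!$. By the correspondence principle there are $\bZ^N$-systems $(Y_n,\nu_n)$, sets $B_n$, and vectors $a_{j,n}\in\bZ^N$ such that
\[
\nu_n\Big(B_n\cap\bigcap_j(n!\,g_ja_{j,n})\cdot B_n\Big)<\nu_n(B_n)^{m+1}-\eps
\]
whenever $g_j\in G(\bQ)$ and the matrices $n!\,g_j$ are integral. The groups $\Lambda_n=(\cA\cap\frac1{n!}\Mat_N(\bZ))^m$ increase to $V$. Let $\Lambda_n$ act on $Y_n$ through the homomorphism
\[
(A_1,\ldots,A_m)\longmapsto\sum_jn!\,A_ja_{j,n}\in\bZ^N.
\]

Let $\lambda_n$ be the law on $\{0,1\}^V$ of $(1_{u\cdot B_n})_{u\in\Lambda_n}$, extended by zero outside $\Lambda_n$. A weak* limit point $\lambda$ is invariant under translation by $V$, and
\[
\int\omega_0\,\omega_{g_1e_1}\cdots\omega_{g_me_m}\,d\lambda\leq\Big(\int\omega_0\,d\lambda\Big)^{m+1}-\eps\quad\text{for all $g_j\in G(\bQ)$}.
\]
This contradicts Theorem \ref{main}. \qed

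\section{Appendix II: Checking the local conditions}

Suppose that a homogeneous rational polynomial $\Psi$ of positive degree has no non-trivial zero in $\bQ_v^N$. For $a\in\bZ^N\setminus\{0\}$, the set $\{x\in\bQ_v^N:\Psi(x)=\Psi(a)\}$ is then compact and does not contain $0$. Apply Lemma \ref{colour} to its rational points. For every $k$ we obtain $E$ with $d^*(E)\geq\delta$ and $\Psi(ka)\notin\Psi(E-E)$. So $\Psi$ does not have uniform patterns.

\subsection{Proof of Theorem \ref{norm}}
If $K_v$ is a division algebra, the preceding remark applies. Suppose that no $K_v$ is a division algebra. Let $G$ be the identity component of the algebraic group of elements of norm one, acting on $K$ by left multiplication. Each $K_v$ contains an idempotent $e\neq0,1$. Put $r=\dim eK_v$. The elements
\[
c^{N-r}e+c^{-r}(1-e),\qquad c\in\bQ_v^*,
\]
form a one-parameter torus of elements of norm one, so they lie in $G(\bQ_v)$. When $|c|_v\neq1$ they have no eigenvalue of absolute value one. So $G(\bQ_v)$ is unbounded on every composition factor, and Theorem \ref{general} applies. \qed

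\subsection{Proof of Theorem \ref{quad}(a)}
If $Q$ has no non-trivial rational zero, then by the Hasse--Minkowski theorem it has none over some $\bQ_v$, and the remark applies. Otherwise $\SO(Q)$ contains a $\bQ$-split torus, which acts on a hyperbolic plane with weights $\pm1$. For $N=2$ this gives condition (iii) directly. For $N\geq3$ it does so because the representation is absolutely irreducible. \qed

\end{document}
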